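\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs,enumerate}
\usepackage[linktocpage]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{ta}{Theorem A}
\newtheorem*{tb}{Theorem B}
\newtheorem*{tc}{Theorem C}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\FF}{\mathbb F}
\newcommand{\sB}{\mathscr B}
\newcommand{\sC}{\mathscr C}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sym}{Sym}
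\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Frac}{Frac}

\begin{document}
\title[Poisson Dixmier-Moeglin equivalence and arithmetic monodromy]{The Poisson Dixmier-Moeglin equivalence and arithmetic monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A complex affine Poisson algebra satisfies the Poisson Dixmier-Moeglin equivalence when its locally closed, primitive and rational Poisson prime ideals coincide. Four is the smallest dimension in which this can fail, and every second order algebraic differential equation defines a Poisson algebra of dimension four.

We decide the equivalence for all linearizable equations with Zariski dense monodromy: it fails exactly when the equation describes the complex geodesics of a Picard modular surface. This is deduced from an arithmeticity theorem. If a Zariski dense $\SL_3(\CC)$-local system on a quasi-projective surface has infinite but non-dense monodromy on infinitely many curves, then, up to a finite cover and a Galois conjugation, it is pulled back from a Picard modular surface. No discreteness, integrality or Hodge structure is assumed.
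\end{abstract}

\subjclass[2020]{17B63, 13N15, 14D07, 22E40}
\keywords{Dixmier-Moeglin equivalence, Poisson algebras, monodromy, harmonic bundles, arithmetic groups}

\maketitle
\tableofcontents

\section{Introduction}
Dixmier and Moeglin showed that the primitive ideals of the enveloping algebra of a finite dimensional complex Lie algebra can be recognized both topologically and algebraically. The same question makes sense for a complex affine Poisson algebra $A$. A Poisson prime ideal $\mathfrak p$ of $A$ is called
\begin{itemize}
\item {\it locally closed} if it is a locally closed point of the Poisson prime spectrum ${\rm P.spec}\,A$;
\item {\it Poisson primitive} if it is the largest Poisson ideal inside some maximal ideal; and
\item {\it Poisson rational} if the Poisson center of $\Frac(A/\mathfrak p)$ is $\CC$.
\end{itemize}
When the three notions agree, $A$ satisfies the {\it Poisson Dixmier-Moeglin equivalence}.

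Brown and Gordon \cite{BG} asked whether this always happens. It does for suitable torus actions \cite{Go} and for cocommutative Poisson Hopf algebras \cite{LL}. Bell, Launois, Le\'on S\'anchez and Moosa \cite{BLLM} proved it in Krull dimension at most three and gave counterexamples from dimension four on. Luo, Wang and Wu \cite{LWW} then described failure topologically: it occurs exactly when the minimal Poisson primes over some Poisson prime form an infinite set of cardinality less than $|\CC|$. One would like to know what can produce such a set. In \cite{BLLM} it comes from the torsion points in the Manin kernel of an elliptic curve. We show that, for a natural class of four dimensional Poisson algebras, it can only come from an arithmetic group.

Let $S$ be a smooth affine surface with an \'etale map $(x,y):S\to\CC^2$, and let $f\in\mathcal O(S)[p]$. To the differential equation
\begin{equation}\label{eq:ode}
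y''=f(x,y,y')
\end{equation}
we attach the Poisson algebra
\begin{equation}\label{eq:Af}
A_f=\mathcal O(S)[p,z],\qquad \{F,G\}=\partial_zF\,\delta G-\delta F\,\partial_zG,\qquad \delta=\partial_x+p\,\partial_y+f\,\partial_p .
\end{equation}
This passage from a derivation to a Poisson bracket is the one used in \cite{BLLM}. The equation is {\it linearizable} if $S$ is covered by holomorphic charts with values in $\PP^2$ that take solution curves into lines. Continuing one chart analytically gives a monodromy representation $\pi_1(S)\to\PGL_3(\CC)$.

Let $K\subseteq\CC$ be a CM field, and let $H$ be a Hermitian form on $K^3$ that has signature $(2,1)$ at the given archimedean place and is definite at the others. The negative lines of $H$ form a ball $\BB\subseteq\PP^2$. By a {\it Picard modular surface} we mean the quotient of $\BB$ by a neat arithmetic subgroup of $\SU(H)$. Its {\it complex geodesics} are the images of the intersections of $\BB$ with lines.

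\begin{ta}[Theorem \ref{thm:Poisson}]
Suppose that \eqref{eq:ode} is linearizable with Zariski dense monodromy. Then $A_f$ fails the Poisson Dixmier-Moeglin equivalence if and only if some finite \'etale cover of $S$ has an \'etale morphism to a Picard modular surface that takes solution curves into complex geodesics.
\end{ta}

So the equivalence holds as soon as the monodromy group is Zariski dense and is not an arithmetic lattice of ${\rm PU}(2,1)$. The ``if'' part of Theorem A rests on classical facts. The ``only if'' part has to construct an arithmetic group from an infinite set of Poisson primes, and it follows from a general theorem on local systems.

\begin{tb}[Theorem \ref{thm:main}]
Let $S$ be a smooth quasi-projective surface and let $\rho:\pi_1(S)\to\SL_3(\CC)$ have Zariski dense image. The following are equivalent.
\begin{enumerate}[\rm(i)]
\item On infinitely many irreducible curves in $S$, the monodromy group is infinite and not Zariski dense.
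\item On a finite \'etale cover of $S$, a Galois conjugate of $\rho$ is the pullback of the standard representation by a dominant morphism to a Picard modular surface.
\end{enumerate}
\end{tb}

The closest earlier result is that a finite volume ball quotient with infinitely many maximal totally geodesic subvarieties is arithmetic. It is due to Bader, Fisher, Miller and Stover \cite{BFMS} and to Baldi and Ullmo \cite{BU}. Representations of lattices that are small on many geodesic submanifolds are studied in \cite{BMSU}. Subvarieties with small monodromy are studied for integral variations of Hodge structure in \cite{BKU}, and from the side of functional transcendence in \cite{BCFN,BUr}. The arithmeticity results just cited start from a lattice. In Theorem B the surface, the representation and the curves are all arbitrary, and the Hodge structure, the integrality and the lattice are conclusions.

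The new step is Proposition \ref{prop:nilpotent}, which says that the Higgs field of such a representation is nilpotent. We prove it by applying a count in the style of Darboux and Jouanolou \cite{Jo} to the norm of a spectral projector. We then use Simpson's circle action \cite{Si2} and the integrality argument of Esnault and Groechenig \cite{EG}. The route from rigidity through integrality to a modular variety is modelled on the work of Corlette and Simpson in rank two \cite{CS}.

Appell's hypergeometric functions give explicit equations to which Theorem A applies. They lead to Poisson algebras $A_\mu$ on the polynomial ring in four variables, with brackets written out in \eqref{eq:fmu} and \eqref{eq:Amu}. We denote fractional parts by $\langle\cdot\rangle$.

\begin{tc}[Theorem \ref{thm:Appell}]
Let $\mu_1,\dots,\mu_5\in(0,1)$ be rational numbers with sum $2$ and least common denominator $d$. Then $A_\mu$ fails the Poisson Dixmier-Moeglin equivalence if and only if $\sum_i\langle r\mu_i\rangle\in\{1,4\}$ for every $r\in(\ZZ/d)^\times\setminus\{\pm1\}$.
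\end{tc}

These results do not classify all counterexamples of dimension four. Equations with smaller monodromy, such as the one attached to a Manin kernel, and equations that are not linearizable are not treated.

The paper is arranged as follows. Section \ref{S:curves} contains elementary facts on curves with small monodromy. In Section \ref{S:harmonic} we recall what we need on harmonic bundles and prove the nilpotence statement. Theorem B is proved in Section \ref{S:main}. In Section \ref{S:Poisson} we return to Poisson algebras and prove Theorems A and C.

\medskip
\centerline{\it Varieties are complex, irreducible and quasi-projective unless stated otherwise.}

\section{Special curves and developing maps}\label{S:curves}
In this section $S$ is a smooth surface with universal cover $\widetilde S$, and $\rho:\pi_1(S)\to\SL_3(\CC)$ has Zariski dense image. The {\it monodromy group} of a curve in $S$ is the image of the fundamental group of its smooth locus. We often use that a dominant morphism of smooth varieties has image of finite index on fundamental groups, and that an open immersion is surjective on them.

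\begin{lemma}\label{lem:groups}
\begin{enumerate}[\rm(i)]
\item A subgroup of $\SL_3(\CC)$ that is not Zariski dense has a subgroup of finite index that is reducible or preserves a nondegenerate quadratic form.
\item There is an $N$ such that a subgroup of $\SL_3(\CC)$ is Zariski dense if and only if it acts irreducibly on $\Sym^N\CC^3$.
\end{enumerate}
\end{lemma}
\begin{proof}
A proper connected closed subgroup is reducible or conjugate to ${\rm SO}_3$, which gives (i). An infinite proper closed subgroup is reducible, monomial, or preserves a conic, so it is reducible on $\Sym^N\CC^3$ for $N\ge2$. By Jordan's theorem, the irreducible representations of finite subgroups have bounded dimension. This gives (ii).
\end{proof}

\begin{definition}
A curve in $S$ is {\it special} if its monodromy group is not Zariski dense. A set of curves is {\it dense} if their tangent lines are Zariski dense in the threefold $\PP(TS)$. The representation $\rho$ is {\it fibred} if there are dominant morphisms from a smooth surface $\Sigma$ to $S$ and to a smooth curve $B$ such that $\pi_1(\Sigma)\to\PGL_3(\CC)$ factors through $\pi_1(B)$.
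\end{definition}

\begin{lemma}\label{lem:fibred}
\begin{enumerate}[\rm(i)]
\item If $\rho$ is fibred, then its special curves are not dense, and all but finitely many have finite monodromy.
\item If $\rho$ is not fibred, then every infinite set of special curves is dense. In particular, only finitely many special curves are tangent to a given algebraic foliation.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Shrink $\Sigma$ so that it is finite \'etale over an open subset of $S$. A curve in $\Sigma$ that dominates $B$ has Zariski dense monodromy. So the special curves meeting this open subset lift to curves in the fibres of $\Sigma\to B$, and both claims follow.

(ii) Suppose that infinitely many special curves have their tangent lines in a proper closed subset of $\PP(TS)$. Then infinitely many lift to one irreducible surface in $\PP(TS)$, which dominates $S$. A smooth open subset $\Sigma$ of this surface is \'etale over $S$ and carries a tautological foliation tangent to the lifts. By \cite{Jo}, a foliation of a surface with infinitely many algebraic leaves has a rational first integral. After shrinking $\Sigma$, we get a morphism $\Sigma\to B$ that is a topological fibre bundle with connected fibres, some of which are special. The monodromy group of a fibre is normal in a Zariski dense group and is not Zariski dense. Hence it is central, and $\rho$ is fibred.
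\end{proof}

Let $\varphi:\widetilde S\to\PP^2$ be holomorphic, generically \'etale, and equivariant for some representation $\pi_1(S)\to\PGL_3(\CC)$. Choose \'etale coordinates $(x,y)$ on a Zariski open set and a local lift $e$ of $\varphi$ to $\CC^3$. A curve $y=y(x)$ is mapped into a line exactly when $\det(e,e',e'')=0$, where the primes denote derivatives along the curve. The coefficient of $y''$ in this determinant is $\det(e,e_x,e_y)$. So the condition reads $y''=f_\varphi(x,y,y')$, where $f_\varphi$ is a polynomial in $y'$ of degree at most three with single-valued meromorphic coefficients. We call $\varphi$ an {\it algebraic developing map} if these coefficients are rational functions on $S$.

\begin{lemma}\label{lem:unique}
If two algebraic developing maps take the lifts of a common dense set of curves into lines, then they differ by an element of $\PGL_3(\CC)$.
\end{lemma}
\begin{proof}
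The rational function $f_\varphi-f_{\varphi'}$ on $\PP(TS)$ vanishes on a Zariski dense set, so it is zero. Hence $\varphi'\circ\varphi^{-1}$ is a local biholomorphism of $\PP^2$ taking lines to lines. It is classical that such a map is projective.
\end{proof}

We also record the standard properties of Picard modular surfaces.

\begin{lemma}\label{lem:Picard}
Let $M=\Lambda\backslash\BB$ be a Picard modular surface.
\begin{enumerate}[\rm(i)]
\item $M$ is quasi-projective, and every holomorphic map from a smooth variety to $M$ is algebraic.
\item $M$ has a dense set of algebraic complex geodesics whose monodromy groups are infinite and reducible.
\item A meromorphic function on $\PP(TM)$ that is constant along the tangent lifts of the complex geodesics is constant.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) These are the theorems of Baily--Borel and of Borel \cite{Bo}.

(ii) Let $v\in K^3$ with $H(v,v)>0$. The stabilizer of $v^\perp$ in $\Lambda$ acts on the disc $\BB\cap\PP(v^\perp)$ as an arithmetic lattice, and the quotient maps algebraically to $M$ by (i). These curves are dense because $K^3$ is dense in $\CC^3$.

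(iii) The lifts are the images of the orbits of ${\rm S}({\rm U}(1,1)\times{\rm U}(1))$ on $\Lambda\backslash\SU(2,1)$. This action is ergodic by Moore's theorem \cite{Moore}.
\end{proof}

\section{Harmonic bundles}\label{S:harmonic}
A Hermitian metric $h$ on a flat bundle $(V,\nabla)$ gives a decomposition $\nabla=\nabla_h+\theta+\theta^*$, with $\nabla_h$ unitary and $\theta$ of type $(1,0)$. The metric is {\it harmonic} if $\nabla_h^{0,1}$ defines a holomorphic structure $E$ on $V$ for which $\theta$ is holomorphic, and $\theta\wedge\theta=0$. Then $\nabla_h+\lambda\theta+\bar\lambda\theta^*$ is flat whenever $|\lambda|=1$. A harmonic bundle on a smooth variety is {\it tame and purely imaginary} if the eigenvalues of the {\it Higgs field} $\theta$ have at most logarithmic poles at infinity, with purely imaginary residues. This is automatic when $\theta$ is nilpotent, and it is preserved by algebraic pullbacks and tensor operations. All our harmonic bundles are of this kind. We use the following results.

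\begin{enumerate}[(H1)]
\item \cite[Part 5]{Mo1} An irreducible flat bundle has such a metric, unique up to a scalar. For any such metrics, the orthogonal projector onto a flat subbundle is flat, and flat homomorphisms commute with $\nabla_h$, $\theta$ and $\theta^*$.

\item \cite{Mo1}, \cite[Chapter 21]{Mo2} Take a smooth compactification of a surface with simple normal crossing boundary, given locally by $u=0$, where $u=u_1$ or $u=u_1u_2$. Near a boundary point, $E$ has a holomorphic frame in which $\theta$ has logarithmic poles. Up to factors bounded by powers of $|\log|u||$, the metric $h$ is comparable to a diagonal metric whose entries in this frame are products of real powers of the $|u_i|$. For a logarithmic vector field $\xi$, the norm of $\theta(\xi)$ is bounded by a power of $|\log|u||$.

\item \cite[\S4]{Si1} If a holomorphic endomorphism $P$ of $E$ commutes with $\theta$, then $\log\|P\|$ is plurisubharmonic, where $\|\cdot\|$ is the Hilbert--Schmidt norm. If $\|P\|$ is constant, then $P$ is flat. Both statements come from the Bochner formula.

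\item \cite[\S2]{Si1} If $\theta$ is nilpotent on a hyperbolic curve, then its norm with respect to the Poincar\'e metric is bounded by a constant depending only on the rank. This is an application of the Ahlfors lemma.

\item \cite{Sch,Deng} Suppose that $E=E^n\oplus\dots\oplus E^0$ is a $\nabla_h$-parallel orthogonal decomposition with $\theta(E^i)\subseteq E^{i-1}\otimes\Omega^1$, that is, a complex variation of Hodge structure. Then $E^n$ is an algebraic subbundle of $V$, for the algebraic structure in which $\nabla$ has regular singularities.
\end{enumerate}

For the rest of this section, $\rho:\pi_1(S)\to\SL_3(\CC)$ is Zariski dense and not fibred, and $(E,\theta,h)$ is its harmonic bundle. Note that $\tr\theta=0$. Lemma \ref{lem:groups}(i) and (H1) give the following alternative.

\begin{lemma}\label{lem:alternative}
On a finite cover of any special curve, either there is a flat orthogonal projector of rank one, which commutes with $\theta$, or there is a flat nondegenerate quadratic form, for which $\theta$ and $\theta^*$ are skew. \qed
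\end{lemma}

Suppose now that $\theta$ is not nilpotent. Its characteristic polynomial is algebraic by (H2), and the operators $\theta(\xi)$ commute with each other. So there is a smooth surface $\Sigma$, finite \'etale over an open subset of $S$, on which the eigenvalues of $\theta$ are algebraic $1$-forms $\eta_1,\eta_2,\eta_3$. On any smooth compactification $\overline\Sigma$ with simple normal crossing boundary $\Delta$ they are logarithmic forms, and therefore closed. The pullback of $\rho$ to $\Sigma$ is still Zariski dense and not fibred.

The $\eta_i$ have sum zero and are not all zero, so one of them is a simple eigenvalue. Let $\eta_1$ be any such. Shrink $\Sigma$ so that $\eta_1-\eta_2$ and $\eta_1-\eta_3$ have no zeros. The spectral projector
\begin{equation}\label{eq:P}
P=\frac{(\theta(\xi)-\eta_2(\xi))(\theta(\xi)-\eta_3(\xi))}{(\eta_1(\xi)-\eta_2(\xi))(\eta_1(\xi)-\eta_3(\xi))}
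\end{equation}
does not depend on the general tangent vector $\xi$. It is holomorphic on $\Sigma$ and commutes with $\theta$. So
$$\psi=\log\|P\|$$
is plurisubharmonic. We have $\psi\ge0$, with equality exactly where $P$ is orthogonal.

The entries of $P$ in the frames of (H2) are meromorphic. Near a general point of a component $\Delta_j=\{s=0\}$ of $\Delta$, we therefore have
\begin{equation}\label{eq:weight}
\psi=-w_j\log|s|+O\bigl(\log|\log|s||\bigr)
\end{equation}
for a real number $w_j\ge0$. We call $w_j$ the {\it weight} of $\Delta_j$, and we put $W=\sum_jw_j\Delta_j$.

\begin{lemma}\label{lem:key}
Let $\overline\Sigma$ be any compactification as above.
\begin{enumerate}[\rm(i)]
\item The divisor $W$ is nef and nonzero.
\item Let $\omega$ be a closed rational $1$-form on $\overline\Sigma$. If $\omega$ is holomorphic near $\supp W$ and pulls back to zero on every component of $\supp W$, then $\omega=0$.
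\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $s_j$ be a local equation of $\Delta_j$. By \eqref{eq:weight}, the plurisubharmonic function $\psi+\sum_jw_j\log|s_j|$ is $o(|\log|s_j||)$ near a general point of $\Delta_j$. So it extends plurisubharmonically across $\Delta$, with generic Lelong number zero along each component. These extensions are the local potentials of a closed positive current in the class of $W$ that puts no mass on any curve. On a surface, such a class is nef \cite{Bou}. If $W=0$, then $\psi$ is plurisubharmonic on $\overline\Sigma$ and hence constant. By (H3), $P$ is then flat, which contradicts the irreducibility of $\rho$ on $\Sigma$.

(ii) We argue as in the fibration criteria of \cite{To,Pe}. Suppose that $\omega\ne0$, and let $W_0$ be the part of $W$ on one connected component of its support. The periods of $\omega$ on $\supp W_0$ vanish. So on a neighborhood $U$ of $\supp W_0$ we have $\omega=dg$, with $g$ holomorphic and zero on $\supp W_0$. Write ${\rm div}\,g=G_0+G_1$, where $G_0$ is supported on $\supp W_0$ and $G_1$ has no component there. Then
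$$0=W_0\cdot{\rm div}\,g=W\cdot G_0+W_0\cdot G_1 .$$
Both terms on the right are nonnegative, so $G_1$ does not meet $\supp W_0$. After shrinking $U$, the zero set of $g$ is therefore compact, and so are the nearby fibres of $g$.

The components of these fibres give infinitely many projective curves that meet $\Sigma$, avoid $\supp W$, and are tangent to the foliation $\omega=0$. On each of them $\psi$ extends to a subharmonic function, so it is constant. By (H3), $P$ is flat along these curves, and so they are special. This contradicts Lemma \ref{lem:fibred}(ii).
\end{proof}

\begin{lemma}\label{lem:count}
The function $\psi$ vanishes identically on only finitely many curves in $\Sigma$.
\end{lemma}
\begin{proof}
Suppose that there are infinitely many such curves. We first separate any finite number of them from $\supp W$, keeping control of the boundary.

Cover $\Delta$ by finitely many relatively compact charts as in (H2). In each chart, up to an error $O(\log|\log|u||)$, the function $\psi$ is the maximum of finitely many functions $\log|g|+\sum_i c_i\log|u_i|$, where $g$ is an entry of $P$ and the $c_i$ are real. Blow up boundary points until, in each chart, the divisors of these $g$ together with $\Delta$ have normal crossings along $\Delta$. Then \eqref{eq:weight} holds at all points of $\Delta$ outside a finite set $Z$ that contains the nodes. At each point of $Z$ there are coordinates $(s,t)$, with $u=s$ or $u=st$, in which
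$$\psi=\max_k\bigl(\alpha_k\log|s|+\beta_k\log|t|\bigr)+O\bigl(\log|\log|u||\bigr).$$
Let $b$ be the number of components of $\Delta$ on this model plus $2|Z|$.

Toric blow-ups in the coordinates $(s,t)$ replace a point of $Z$ by a chain of curves indexed by primitive vectors $(m,n)$ with positive entries. The weight of such a curve is $w(m,n)=\max_k(-m\alpha_k-n\beta_k)$. Since $w$ is convex and nonnegative, the curves of weight zero in each chain are consecutive. So, after any number of toric blow-ups, at most $b$ boundary components of weight zero meet $\supp W$.

Discard the finitely many curves that have a branch $\{t=0\}$ at a point of $Z$, and let $C_1,\dots,C_l$ be any of the others. A branch of $\overline{C_i}$ at a point of $\Delta\setminus Z$ meets a component of weight zero, by \eqref{eq:weight}. If $s$ and $t$ vanish to orders $m$ and $n$ on a branch at a point of $Z$, then $w(m,n)=0$. After enough toric blow-ups, this branch meets the boundary only on the curve indexed by the ray through $(m,n)$. We obtain a model $\overline\Sigma$ on which all the $\overline{C_i}$ avoid $\supp W$.

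Now we count. Let $r$ be the dimension of the real N\'eron--Severi space of $\overline\Sigma$ modulo the span of the boundary components. It is not changed by blowing up boundary points, so we may take $l\ge r+b+2$. Consider the numerically trivial real divisors $D$ supported on $\Delta\cup\bigcup_i\overline{C_i}$ whose coefficients vanish on all components of weight zero meeting $\supp W$. Each of them splits as $D=D'+D''$, with $D''$ supported on $\supp W$ and $D'$ disjoint from $\supp W$. The divisors $D'$ form a vector space of dimension at least $l-r-b\ge2$. For any two of them, $D_1'\cdot D_2'=D_1'\cdot D_2=0$. By the Hodge index theorem, their numerical classes span at most a line. Hence some nonzero $D'$ is numerically trivial.

By the $\partial\bar\partial$-lemma, the current of integration on $D'$ equals $dd^cv$ for a real function $v$. Then $\omega=\partial v$ is a nonzero closed rational $1$-form with poles only on $\supp D'$. On each component of $\supp W$, the function $v$ is harmonic and therefore constant. This contradicts Lemma \ref{lem:key}(ii).
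\end{proof}

\begin{proposition}\label{prop:nilpotent}
If $\rho$ is Zariski dense, is not fibred, and has infinitely many special curves, then its Higgs field is nilpotent.
\end{proposition}
\begin{proof}
Suppose not, and keep the notation above. The forms $\eta_i$ span a $\CC$-vector space of dimension one or two.

Assume that the dimension is one. Then $\eta_1\ne0$, since it is a simple eigenvalue that we may choose to be nonzero. By \eqref{eq:P}, $P$ is a polynomial in $\theta(\xi)/\eta_1(\xi)$ with constant coefficients. By the last statement of (H2), a boundary component can have positive weight only if $\eta_1$ vanishes along it as a section of $\Omega^1(\log\Delta)$. The residue of $\eta_1$ on a boundary component is constant, so it is zero on every component that meets $\supp W$. Thus $\omega=\eta_1$ contradicts Lemma \ref{lem:key}(ii).

Assume that the dimension is two. Then all the forms $\eta_i$ and $\eta_i-\eta_j$, for $i\ne j$, are nonzero. By Lemma \ref{lem:fibred}(ii), there are infinitely many special curves in $\Sigma$ on which none of them pulls back to zero. On such a curve $\det\theta\ne0$, so $\theta$ is not skew for a nondegenerate quadratic form. By Lemma \ref{lem:alternative}, on a finite cover of the curve, $\theta$ commutes with an orthogonal projector of rank one. As the eigenvalues are distinct, this is one of the three spectral projectors. After renumbering, it is $P$ for infinitely many curves. This contradicts Lemma \ref{lem:count}.
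\end{proof}

\section{Main results}\label{S:main}
We need three more lemmas. In all of them, $\rho:\pi_1(S)\to\SL_3(\CC)$ is Zariski dense and the set $\sC$ of its special curves is dense. By Lemma \ref{lem:fibred}, $\rho$ is not fibred and every infinite subset of $\sC$ is dense.

Let $\sB$ be the set of conjugacy classes of Zariski dense representations $\pi_1(S)\to\SL_3(\CC)$ for which every curve in $\sC$ is special. By Lemma \ref{lem:groups}(ii), $\sB$ is a constructible subset of the character variety, defined over $\QQ$. Each curve imposes a closed condition, so finitely many curves $C_1,\dots,C_m\in\sC$ suffice to define $\sB$. No member of $\sB$ is fibred, by Lemma \ref{lem:fibred}(i). So all members have nilpotent Higgs fields, by Proposition \ref{prop:nilpotent}.

\begin{lemma}\label{lem:finite}
The set $\sB$ is finite.
\end{lemma}
\begin{proof}
By the Lefschetz theorem there is a smooth hyperbolic curve $Y\subseteq S$ such that $\pi_1(Y)\to\pi_1(S)$ is surjective. Let $\gamma$ be a loop in $Y$. By (H4), the norm of the parallel transport along $\gamma$ is bounded in terms of the hyperbolic length of $\gamma$, uniformly on $\sB$. So each trace function is bounded on $\sB$. These functions separate the points of $\sB$, and a bounded constructible subset of an affine space is finite.
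\end{proof}

The next proof is that of \cite{EG}, with the conditions along the curves $C_j$ in place of cohomological rigidity.

\begin{lemma}\label{lem:integral}
The traces of every member of $\sB$ are algebraic integers in a number field.
\end{lemma}
\begin{proof}
As $\sB$ is finite and defined over $\QQ$, its members are defined over a number field. For a large prime $\ell$, they all take values in $\SL_3(\mathcal O_\lambda)$, where $\mathcal O_\lambda$ is the ring of integers of an $\ell$-adic field, with residue field $\FF_\lambda$. Let $\ell'$ be any other prime.

Spread out $S$, the smooth loci of the $C_j$, and normal crossing compactifications of these varieties over a finitely generated ring. Reduce them at a closed point of good reduction with residue field $\FF_q$, where $q$ is prime to $\ell\ell'\,|\SL_3(\FF_\lambda)|$. For $l\in\{\ell,\ell'\}$, let $\sB_l$ be the set of isomorphism classes of tame lisse $\overline{\QQ}_l$-sheaves of rank three on $S_{\overline{\FF}_q}$ whose monodromy is Zariski dense in $\SL_3$ and is not so on any $C_j$. Grothendieck's specialization maps onto the tame fundamental groups are surjective, and they are compatible with the maps $C_j\to S$. So $\sB_l$ injects into the set of $\overline{\QQ}_l$-points of $\sB$, and the points in its image have integral traces. Specialization is an isomorphism on the quotients prime to $q$, so our choice of $q$ gives $|\sB_\ell|=|\sB|$.

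The Frobenius permutes the finite set $\sB_\ell$. After enlarging $\FF_q$, every member therefore descends to an irreducible lisse sheaf on $S_{\FF_q}$ with determinant of finite order \cite[\S1.3]{De}. Fix an isomorphism $\overline{\QQ}_\ell\cong\overline{\QQ}_{\ell'}$. By Lafforgue and Drinfeld \cite{La,Dr}, such a sheaf is pure of weight zero and has a {\it companion}, that is, a lisse $\overline{\QQ}_{\ell'}$-sheaf with corresponding characteristic polynomials of Frobenius. Companions of tame sheaves are tame; see the proof of \cite[Theorem 1.1]{EG}.

A pure lisse sheaf on a smooth variety is geometrically semisimple, and the dimension of its geometric invariants can be read from its $L$-function \cite{De}. So, on $S$ and on each $C_j$, passing to companions preserves the dimension of the geometric invariants in every tensor construction. These dimensions detect whether the monodromy is Zariski dense in $\SL_3$, and whether two irreducible sheaves are isomorphic. We obtain an injection $\sB_\ell\to\sB_{\ell'}$. Hence $|\sB_{\ell'}|=|\sB|$, and every $\overline{\QQ}_{\ell'}$-point of $\sB$ has integral traces. As $\ell'$ was arbitrary, the lemma follows.
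\end{proof}

\begin{lemma}\label{lem:Hodge}
Every $\rho'\in\sB$ preserves a nondegenerate Hermitian form. Suppose that the form is indefinite. Then, after possibly replacing $\rho'$ by its complex conjugate, the following hold.
\begin{enumerate}[\rm(i)]
\item There is a $\rho'$-equivariant algebraic developing map $\varphi$ from $\widetilde S$ to the ball defined by the form.
\item For all but finitely many $C\in\sC$, the map $\varphi$ takes the lifts of $C$ into lines, and the monodromy of $C$ is a sum of irreducible representations of ranks one and two.
\end{enumerate}
Any two members of $\sB$ with indefinite forms are projectively equivalent, up to complex conjugation.
\end{lemma}
\begin{proof}
Let $(E,\theta,h)$ be the harmonic bundle of $\rho'$. For $|\lambda|=1$, let $\rho'_\lambda$ be the monodromy of $\nabla_h+\lambda\theta+\bar\lambda\theta^*$. It depends continuously on $\lambda$. On each $C\in\sC$ there is a nontrivial flat projector on $\Sym^NV$, and by (H1) it stays flat for every $\lambda$. So $\rho'_\lambda\in\sB$ for $\lambda$ near $1$. Lemma \ref{lem:finite} then gives $\rho'_\lambda\cong\rho'$ for some $\lambda$ that is not a root of unity.

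We now argue as in \cite[\S4]{Si2}. By (H1) there is a unitary $\nabla_h$-parallel automorphism of $E$ that conjugates $\theta$ to $\lambda\theta$. Since $\rho'$ is irreducible, its eigenspaces form a decomposition $E=E^n\oplus\dots\oplus E^0$ as in (H5), in which $\theta$ is nonzero on each $E^i$ with $i>0$. The Hermitian form $\sum_i(-1)^ih|_{E^i}$ is flat, and it is definite only if $n=0$.

Suppose that $n>0$. The complex conjugate of $\rho'$ is its dual, so we may assume that $E^n$ has rank one. This line bundle defines a holomorphic equivariant map $\varphi:\widetilde S\to\PP^2$ with differential $\theta|_{E^n}$. We make two observations.
\begin{enumerate}[(a)]
\item By (H2), the conditions $\theta(\xi)=0$ and $\theta(\xi)^2=0$ define algebraic subsets of $\PP(TS)$. If such a subset is proper, then it contains the tangent lines of only finitely many curves in $\sC$.
\item Suppose that $\varphi$ has generic rank one, and that $\varphi$ is nonconstant on a lift of some curve. Then this lift does not map into an algebraic curve of $\PP^2$. Otherwise, by the constant rank theorem and analytic continuation, all of $\varphi(\widetilde S)$ would lie in that algebraic curve. Its Zariski closure would then be a $\rho'$-invariant curve.
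\end{enumerate}

Suppose that $n=2$. All the $E^i$ are line bundles, so $\varphi$ has generic rank one. By (a), there is a curve $C\in\sC$ on which $\theta^2\ne0$. There $\theta$ commutes with no projector of rank one. So, by Lemma \ref{lem:alternative}, $\theta^*$ is skew for a flat nondegenerate quadratic form on a finite cover of $C$. The line $E^2$ lies in both the image and the kernel of $\theta^*$, and hence is isotropic. Thus $\varphi$ maps a lift of $C$ into a conic, contradicting (b).

So $n=1$, and $\varphi$ takes values in the ball. By (a), $\theta$ has rank one on all but finitely many $C\in\sC$. A skew operator has even rank. So Lemma \ref{lem:alternative} gives a flat orthogonal splitting $L\oplus L^\perp$ on a finite cover of such a curve, with $L$ of rank one. As $\theta$ is nilpotent, $L\subseteq\ker\theta=E^0$, and therefore $E^1\subseteq L^\perp$. Thus $\varphi$ maps a lift of $C$ nonconstantly into the line $\PP(L^\perp)$. This line is then preserved by the whole monodromy group of $C$, and so is its orthogonal complement $L$. The summand $L^\perp$ is irreducible by (H1), since $\theta$ is nonzero and nilpotent on it. This proves (ii). By (b), $\varphi$ is generically \'etale. By (H5), the determinant defining $f_\varphi$ can be computed from a rational section of $E^1$ and an algebraic connection. This proves (i).

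The last statement follows from (i), (ii) and Lemma \ref{lem:unique}.
\end{proof}

\begin{theorem}\label{thm:main}
Let $S$ be a smooth surface and let $\rho:\pi_1(S)\to\SL_3(\CC)$ have Zariski dense image. The following are equivalent.
\begin{enumerate}[\rm(i)]
\item Infinitely many special curves have infinite monodromy.
\item The special curves are dense.
\item There are a finite \'etale cover $S'\to S$ and a dominant morphism from $S'$ to a Picard modular surface $\Lambda\backslash\BB$ such that $\pi_1(S')\to\Lambda\subseteq\SL_3(\CC)$ is isomorphic to a Galois conjugate of $\rho|_{\pi_1(S')}$.
\end{enumerate}
If these conditions hold, the morphism in {\rm(iii)} can be chosen to take all but finitely many special curves of $S'$ into complex geodesics.
\end{theorem}
\begin{proof}
(i)$\Rightarrow$(ii) is Lemma \ref{lem:fibred}, and (iii)$\Rightarrow$(i) follows from Lemma \ref{lem:Picard}(ii).

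(ii)$\Rightarrow$(iii) Let $\Gamma$ be the image of $\rho$. By Lemma \ref{lem:integral}, its traces generate a number field $K$. Condition (ii) passes to finite \'etale covers. So we may assume that every subgroup of finite index in $\Gamma$ has the same trace field $K$.

All Galois conjugates of $\rho$ lie in $\sB$, and so they preserve Hermitian forms. If all these forms were definite, the traces would be algebraic integers of $K$ with bounded conjugates. There would be only finitely many of them, and $\Gamma$ would be finite by Burnside's theorem. So we may replace $\rho$ by a Galois conjugate and assume that it has properties (i) and (ii) of Lemma \ref{lem:Hodge}.

The $K$-span of $\Gamma$ is a central simple $K$-algebra of dimension nine. By Lemma \ref{lem:Hodge}(ii), the monodromy group of a suitable special curve spans a subalgebra of dimension five. This is impossible in a division algebra of dimension nine, so the span is $M_3(K)$. The $\mathcal O_K$-span of $\Gamma$ is an order in it, because the traces are integral and the trace form is nondegenerate. Thus we may assume that $\Gamma\subseteq\SL_3(K)$ and that $\Gamma$ preserves an $\mathcal O_K$-lattice.

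For each embedding $\tau:K\to\CC$, the group $\tau(\Gamma)$ preserves a Hermitian form, so
$$\overline{\tau(\tr\gamma)}=\tau(\tr\gamma^{-1})\qquad\text{for all }\gamma\in\Gamma .$$
Hence one automorphism of $K$ induces complex conjugation under every embedding. It is nontrivial, since a Zariski dense representation into $\SL_3$ is not self-dual. So $K$ is a CM field. The equations for a $\Gamma$-invariant sesquilinear form are linear over $K$, and therefore $\Gamma$ preserves a nondegenerate Hermitian form $H$ defined over $K$. We choose its sign so that it has signature $(2,1)$.

Suppose that $\tau(H)$ is indefinite. By the last statement of Lemma \ref{lem:Hodge}, after possibly replacing $\tau$ by $\bar\tau$, we have $\tau\circ\rho\cong\rho\otimes\chi$ for a character $\chi$ with $\chi^3=1$. Then $\tau$ fixes the traces of $\rho(\ker\chi)$. These generate $K$, so $\tau$ is the identity. Thus $H$ is definite at all the other archimedean places.

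It follows that a subgroup of finite index in $\Gamma$ lies in a neat arithmetic subgroup $\Lambda$ of $\SU(H)$. On the corresponding cover $S'$, the map $\varphi$ descends to a generically \'etale holomorphic map $S'\to\Lambda\backslash\BB$. It is algebraic by Lemma \ref{lem:Picard}(i). The final assertion is Lemma \ref{lem:Hodge}(ii).
\end{proof}

\section{Applications to the Poisson Dixmier-Moeglin equivalence}\label{S:Poisson}
We return to the equation \eqref{eq:ode} and the Poisson algebra $A_f$ of \eqref{eq:Af}. Put $R=\mathcal O(S)[p]$, and view ${\rm Spec}\,R$ as an open subset of $\PP(TS)$, with $p$ as the slope. A {\it first integral} is an element of $\Frac R$ killed by $\delta$.

\begin{lemma}\label{lem:translate}
The algebra $A_f$ fails the Poisson Dixmier-Moeglin equivalence if and only if all first integrals are constant and the algebraic solution curves of \eqref{eq:ode} are dense.
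\end{lemma}
\begin{proof}
For $F\in A_f$ we have $\{F,x\}=\partial_zF$ and $\{z,F\}=\delta F$. So the Poisson ideals of $A_f$ are the extensions of the $\delta$-ideals of $R$, and the Poisson center of $\Frac A_f$ is the field of first integrals.

By \cite[Theorem 6.2]{LWW}, the equivalence holds if and only if every Poisson rational prime is locally closed. We use two results of \cite[\S7]{BLLM}. First, the equivalence holds in Krull dimension at most three. So $A_f$ fails it exactly when $(0)$ is Poisson rational and not locally closed. Second, if $(0)$ is Poisson rational, then there are only finitely many Poisson primes of height one.

The vector field $\delta$ has no zeros. So the $\delta$-primes of $R$ of height greater than one are the ideals of the tangent lifts of the algebraic solution curves. When $(0)$ is Poisson rational, it is therefore locally closed if and only if these ideals have nonzero intersection, that is, if and only if the curves are not dense.
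\end{proof}

Suppose that \eqref{eq:ode} is linearizable. Two linearizing charts differ by a projective transformation. So any one of them continues to an \'etale algebraic developing map $\varphi_f:\widetilde S\to\PP^2$. This map has a lift $e:\widetilde S\to\CC^3$ with $\det(e,e_x,e_y)=1$, unique up to a cube root of unity. Hence the monodromy lifts to a representation $\rho_f:\pi_1(S)\to\SL_3(\CC)$.

\begin{theorem}\label{thm:Poisson}
Suppose that \eqref{eq:ode} is linearizable with Zariski dense monodromy. The following are equivalent.
\begin{enumerate}[\rm(i)]
\item $A_f$ fails the Poisson Dixmier-Moeglin equivalence.
\item The algebraic solution curves of \eqref{eq:ode} are dense.
\item There are a finite \'etale cover $S'\to S$ and an \'etale morphism from $S'$ to a Picard modular surface $M$ that takes solution curves into complex geodesics.
\end{enumerate}
\end{theorem}
\begin{proof}
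(i)$\Rightarrow$(ii) is Lemma \ref{lem:translate}.

(ii)$\Rightarrow$(iii) The monodromy group of an algebraic solution curve preserves the line into which $\varphi_f$ maps a lift of the curve. So these curves are special for $\rho_f$. Theorem \ref{thm:main} gives a cover $S'$ and a morphism $S'\to M$. By construction, this morphism is induced by an algebraic developing map $\varphi$ that takes the lifts of all but finitely many of these curves into lines. By Lemma \ref{lem:unique}, $\varphi$ and $\varphi_f$ differ by a projective transformation. So $S'\to M$ is \'etale and takes every solution curve into a complex geodesic.

(iii)$\Rightarrow$(i) A solution curve and a complex geodesic are each determined by a point and a direction. So the solution curves on $S'$ are locally the preimages of the complex geodesics, and the algebraic ones are dense by Lemma \ref{lem:Picard}(ii). A first integral is algebraic over the function field of $\PP(TM)$, and the coefficients of its minimal polynomial are constant along complex geodesics. By Lemma \ref{lem:Picard}(iii) it is constant. Now apply Lemma \ref{lem:translate}.
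\end{proof}

Every Picard modular surface occurs in (iii). Indeed, by (H5) its complex geodesics satisfy an equation \eqref{eq:ode} on a suitable affine open subset, and its monodromy is Zariski dense by Borel's density theorem.

In case (iii), the monodromy group of the equation is commensurable with a conjugate of the fundamental group of $M$. This gives a criterion that involves the monodromy alone.

\begin{corollary}\label{cor:criterion}
Suppose that \eqref{eq:ode} is linearizable with Zariski dense monodromy. Unless the monodromy group is conjugate to an arithmetic lattice of ${\rm PU}(2,1)$, the algebra $A_f$ satisfies the Poisson Dixmier-Moeglin equivalence. In particular, it does so if the group is not discrete, or if some trace of $\rho_f$ is not an algebraic integer. \qed
\end{corollary}

We finish with an explicit family. Let $\mu=(\mu_1,\dots,\mu_5)$ consist of rational numbers in $(0,1)$ with sum $2$ and least common denominator $d$. Put $D=xy(x-1)(y-1)(y-x)$ and $S=\{D\ne0\}\subseteq\CC^2$. The integrals
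$$F(x,y)=\int u^{-\mu_1}(u-1)^{-\mu_2}(u-x)^{-\mu_3}(u-y)^{-\mu_4}\,du,$$
taken between the five points $0,1,x,y,\infty$, span the solution space of Appell's system $F_1$, which has dimension three. Differentiating $F(x,y(x))=0$ twice and using this system gives $y''=f_\mu(x,y,y')$, where
\begin{equation}\label{eq:fmu}
\begin{split}
f_\mu={}&\frac{\mu_4\,x(x-1)}{y(y-1)(y-x)}\,p^3
+\Bigl(\frac{\mu_1+\mu_4}{y}+\frac{\mu_2+\mu_4}{y-1}+\frac{\mu_3-2\mu_4}{y-x}\Bigr)p^2\\
&-\Bigl(\frac{\mu_1+\mu_3}{x}+\frac{\mu_2+\mu_3}{x-1}+\frac{2\mu_3-\mu_4}{y-x}\Bigr)p
+\frac{\mu_3\,y(y-1)}{x(x-1)(y-x)} .
\end{split}
\end{equation}
Since $Df_\mu$ is a polynomial, we get a Poisson algebra
\begin{equation}\label{eq:Amu}
A_\mu=\CC[x,y,p,z],\qquad \{z,x\}=D,\quad\{z,y\}=Dp,\quad\{z,p\}=Df_\mu,
\end{equation}
in which $x$, $y$ and $p$ Poisson commute.

We recall the following facts from the theory of Deligne and Mostow \cite{DM}; see also \cite{Lo}. Put $\zeta=e^{2\pi\sqrt{-1}/d}$ and $\alpha_i=e^{2\pi\sqrt{-1}\mu_i}$. A basis of the integrals defines an \'etale map from $\widetilde S$ into a ball. The monodromy group has entries in $\ZZ[\zeta]$, is Zariski dense in $\PGL_3$, and preserves a Hermitian form over $\QQ(\zeta)$. The conjugate of this form under $\zeta\mapsto\zeta^r$ is definite exactly when $\sum_i\langle r\mu_i\rangle\in\{1,4\}$. The local monodromy at the collision of the $i$th and $j$th points has eigenvalues proportional to $(1,1,\alpha_i\alpha_j)$, for a uniform choice of orientation.

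\begin{theorem}\label{thm:Appell}
The algebra $A_\mu$ fails the Poisson Dixmier-Moeglin equivalence if and only if $\sum_i\langle r\mu_i\rangle\in\{1,4\}$ for every $r\in(\ZZ/d)^\times\setminus\{\pm1\}$.
\end{theorem}
\begin{proof}
As in Lemma \ref{lem:translate}, only the zero ideal can violate the equivalence. Inverting $D$ changes neither its rationality nor its local closedness. Replacing $z$ by $z/D$ identifies $A_\mu[D^{-1}]$ with $A_{f_\mu}$. So Theorem \ref{thm:Poisson} applies.

If the condition holds, then a subgroup of finite index in the monodromy group lies in the fundamental group of a Picard modular surface. Lemma \ref{lem:Picard}(i) gives Theorem \ref{thm:Poisson}(iii).

Conversely, suppose that the equivalence fails, and let $r$ be a unit modulo $d$ whose conjugate form is indefinite. By Lemma \ref{lem:Hodge}, the corresponding conjugate of the monodromy is projectively equivalent to the monodromy itself or to its complex conjugate. Comparing local monodromies, we find a sign $\epsilon$ such that the numbers $\beta_i=\alpha_i^{r-\epsilon}$ satisfy $\beta_i\beta_j=1$ for all $i\ne j$. So the five $\beta_i$ are equal to a common sign. Their product is $1$, so they all equal $1$. Hence $r\equiv\epsilon\pmod d$.
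\end{proof}

\begin{example}
The condition of Theorem \ref{thm:Appell} is empty for $d=3,4,6$. So $A_\mu$ fails the equivalence for $\mu=\frac13(1,1,1,1,2)$. It also fails for $\mu=\frac15(2,2,2,2,2)$, where $r=2$ and $r=3$ give the sums $4$ and $1$. For $\mu=\frac1{12}(3,3,5,6,7)$, the value $r=5$ gives the sum $2$, so $A_\mu$ satisfies the equivalence. In this last case the monodromy group is still a lattice in ${\rm PU}(2,1)$, namely one of the nonarithmetic lattices of \cite{DM}.
\end{example}

\end{document}
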